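\documentclass[12pt]{amsproc}

\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sz}[1]{\lVert #1\rVert}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[]{Finite $2$-complexes up to finite covers and stable rank one for odometer crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$2$-complex, $D(2)$ problem, RFRS group, stable rank, exchange ring, crossed product}
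\subjclass[2020]{Primary: 57K20, Secondary: 20C07, 16S35, 19B10}

\begin{abstract}
Two finite $2$-complexes with the same virtually RFRS fundamental group and the same Euler characteristic are shown to have homotopy equivalent finite covers. The underlying theorem on generators of modules is applied to Wall's $D(2)$-complexes, and to algebraic crossed products of universal odometers, which turn out to be exchange rings of stable rank one.
\end{abstract}

\maketitle

\section{Introduction}

The homotopy classification of finite $2$-complexes with a given fundamental group is an old problem in low-dimensional topology. Whitehead showed that any two such complexes become homotopy equivalent after wedging with enough $2$-spheres \cite{Wh}. The difficulty lies in cancelling the spheres, that is, in deciding to what extent the fundamental group and the Euler characteristic determine the complex.

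Cancellation fails already for very familiar groups. The first examples are due to Metzler, for finite abelian groups \cite{Me}, and to Dunwoody, for the trefoil group \cite{Du}. Over the trefoil group there are infinitely many homotopy types with the same Euler characteristic \cite{BD,HJ}. In \cite{Ni} free products of trefoil groups are used to produce infinitely many homotopy types at any prescribed distance above the minimal Euler characteristic, which solves Problem D5 of Wall's list. The related $D(2)$ problem \cite{Wa} asks whether a finite complex that is cohomologically $2$-dimensional has the homotopy type of a finite $2$-complex. Counterexamples have recently been given in \cite{OA,Iv}.

In this paper we solve the classification problem up to finite covers for all virtually RFRS fundamental groups. This class contains the virtually special groups, and in particular right-angled Artin groups, closed hyperbolic $3$-manifold groups and free products of trefoil groups. We prove that two finite $2$-complexes with the same virtually RFRS fundamental group and the same Euler characteristic have homotopy equivalent finite covers. No stabilization is needed, and the Euler characteristic may be minimal. One of the two complexes may even be a $D(2)$-complex, so that the $D(2)$ problem up to finite covers reduces to an inequality between Euler characteristics. We have not found the problem posed in print in this virtual form. The classification without passing to covers remains open, and we obtain no bound on the degree of the cover.

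These results come from a theorem about modules. Let $k$ be $\Z$ or a field, and let $G$ be finitely generated and virtually RFRS. Then any two epimorphisms from $(kG)^n$ onto a $k$-torsion-free module differ by an automorphism defined over a subgroup of finite index. Conclusions of this kind are classically drawn from stable range conditions \cite{War}, which give nothing in the low ranks that matter here. The closest earlier result that we know is due to Kar and Nikolov \cite{KN}. They observe that, for a residually finite group, a single nontrivial relation in a $\Z$-torsion-free module lowers the number of generators over a suitable subgroup of finite index. We need to split off almost all of the relations at once. For this we use the theorem of Kielak \cite{Ki} relating division rings to Novikov rings, in the form given in \cite{JZ,Fi,OS}. Truncating a Novikov inverse on a long cyclic cover is a familiar device, see \cite{Pa}. Our passage from fields to $\Z$ is a prime-by-prime argument in the style of \cite{Sw}; compare also \cite{FIK}.

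We also apply the theorem to crossed products. In \cite{BGK} it is shown that stable rank one is generic for reduced crossed product $C^*$-algebras in two classes of minimal Cantor actions of free groups, and odometers of non-amenable groups are treated in \cite{Be}. For the underlying algebraic crossed products, stable rank one and the exchange property are the natural counterparts of stable rank one and real rank zero. They are well understood for Leavitt path algebras \cite{APS}, but we know of no earlier free minimal measure-preserving action of a non-amenable group whose algebraic crossed product has either property. We show that the action of an infinite, finitely generated, virtually RFRS group on its profinite completion gives both, over every field. By \cite{DMT}, this covers the generic minimal measure-preserving Cantor action of a free group.

The sections are arranged as follows. Section \ref{s:prelim} fixes notation and states the results that we quote. In Section \ref{s:summands} we show that a submodule of a free module contains a free summand of nearly its own rank, over a subgroup of finite index. Section \ref{s:generators} contains the theorem on generators, Theorem \ref{t:main}. In Section \ref{s:complexes} we classify $2$-complexes up to finite covers (Theorem \ref{t:complexes}) and discuss the $D(2)$ problem (Corollary \ref{c:D2}). Section \ref{s:odometer} deals with crossed products (Theorem \ref{t:odometer}).

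\section{Preliminaries}\label{s:prelim}

Modules are right modules, and $k$ denotes either $\Z$ or a field.

\subsection{RFRS groups and their division rings}

A group $G$ is \emph{RFRS} if it has a chain $G=G_0\geq G_1\geq\cdots$ of normal subgroups of finite index, with trivial intersection, such that each $G_{i+1}$ contains the kernel of $G_i\to\Q\otimes G_i^{\mathrm{ab}}$ \cite{Ag}. Such a group is torsion-free and residually finite, and its subgroups are RFRS.

For a field $K$ and a homomorphism $\psi:H\to\Z$, the \emph{Novikov ring} $\widehat{KH}^{\psi}$ consists of the formal sums $\sum_{h\in H}c_hh$ whose support meets $\psi^{-1}((-\infty,t])$ in a finite set for every $t$. We use the following two results.

\begin{theorem}[{\cite[Corollary 1.3]{JZ}, \cite[Corollary 8.3]{Gr}; see \cite[Section 3]{OS}}]\label{t:division}
Let $H$ be a finitely generated RFRS group and let $K$ be a field. Then $KH$ embeds in its Hughes-free division ring $\D_{KH}$. If $H'$ is a normal subgroup of finite index, then $\D_{KH'}\subseteq\D_{KH}$ and multiplication $KH\otimes_{KH'}\D_{KH'}\to\D_{KH}$ is bijective.
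\end{theorem}

\begin{theorem}[{\cite{Ki}, \cite[Appendix]{JZ}; see \cite[Theorem 7.1 and its proof]{OS}}]\label{t:novikov}
Let $H$ and $K$ be as above, and let $A$ be an endomorphism of $(KH)^r$ that is invertible over $\D_{KH}$. Then there are a subgroup $H_1$ of finite index and a homomorphism $\psi:H_1\to\Z$ such that $A$, viewed as an endomorphism of a free $KH_1$-module, is invertible over $\widehat{KH_1}^{\psi}$.
\end{theorem}

\subsection{Size, dimension and rank}\label{ss:rank}

Fix a nontrivial finitely generated RFRS group $G$. The letter $H$ denotes a subgroup of finite index in $G$. To \emph{pass to a subgroup} means to replace $H$ by a subgroup of finite index and to restrict all modules and maps. The index $[G:H]$ can be made arbitrarily large in this way. Free modules always have finite rank.

The \emph{size} of a free $kH$-module $P$ of rank $r$ is $\sz{P}=r/[G:H]$. The \emph{test fields} are $\Q$ and all $\F_p$ if $k=\Z$, and $k$ itself if $k$ is a field. For a finitely generated $kH$-module $N$ and a test field $K$, put
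\[
\dim_KN=\frac{\dim_{\D_{KH}}(N\otimes_{kH}\D_{KH})}{[G:H]},\qquad \dim N=\max_K\dim_KN .
\]
For any submodule $L$ of a free module $P$, put
\[
\rk_KL=\sz{P}-\dim_K(P/L),\qquad \rk L=\min_K\rk_KL=\sz{P}-\dim(P/L).
\]
Thus $[G:H]\rk_KL$ is the dimension of the subspace of $P\otimes_{kH}\D_{KH}$ spanned by the image of $L$. In particular, $\rk_K$ does not increase under homomorphisms of free modules. Every quotient of $P$ has dimension at most $\sz{P}$. By Theorem \ref{t:division}, applied to a normal core, none of these numbers changes when we pass to a subgroup.

If $e_1,\dots,e_n$ is a basis of $P$ over $kH$, then $B=\{e_ih\mid 1\leq i\leq n,\ h\in H\}$ is a basis over $k$, on which $H$ acts freely. A \emph{coordinate set} is a subset $Y\subseteq B$ that is invariant under some subgroup $H'$ of finite index. Then $kY$ is a free $kH'$-module, and we write $\sz{Y}$ for its size. The projection $p_Y:P\to kY$ is $kH'$-linear and has the free kernel $k(B\setminus Y)$. Coordinate sets form a Boolean algebra on which $\sz{\cdot}$ is finitely additive.

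\subsection{Complexes}

All complexes are connected CW complexes. We write $\wt X$ for the universal cover of $X$, and $X_H$ for the cover with fundamental group $H$. A \emph{finite $D(2)$-complex} is a finite complex $X$ of dimension at most $3$ such that $H_3(\wt X)=0$ and $H^3(X;M)=0$ for every coefficient module $M$. Taking $M=C_3(\wt X)$ shows that $\partial_3$ is split injective. Every finite $2$-complex is a $D(2)$-complex.

\subsection{Stable rank and exchange rings}

A unital ring $R$ has \emph{stable rank one} if $aR+bR=R$ implies that $a+by$ is invertible for some $y\in R$. It is an \emph{exchange ring} if for each $a\in R$ there is an idempotent $e\in aR$ with $1-e\in(1-a)R$ \cite{WKN}.

\section{Free summands over subgroups of finite index}\label{s:summands}

Throughout this section $G$ is as in Subsection \ref{ss:rank}. Our goal is Theorem \ref{t:summand}, which finds a large free summand inside a given submodule. We treat fields first.

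\begin{lemma}\label{l:field}
Let $K$ be a field, let $L$ be a submodule of $P=(KH)^n$, and let $\varepsilon>0$. Then there is a coordinate set $Y$ with $p_Y(L)=KY$ and $\sz{Y}>\rk L-\varepsilon$.
\end{lemma}

\begin{proof}
Put $r=[G:H]\rk L$. We may assume that $r\geq1$. Choose $r$ elements of $L$ that are independent over $\D_{KH}$. They are the columns of an $n\times r$ matrix, some $r$ rows of which form a matrix $A$ that is invertible over $\D_{KH}$. After projecting onto these $r$ coordinates, we may assume that $n=r$ and $L\supseteq AP$.

Let $H_1$ and $\psi$ be given by Theorem \ref{t:novikov}. If $\psi=0$, then $A$ is invertible and we take $Y=B$. Otherwise we may assume that $\psi$ is onto. Choose representatives $b_1,\dots,b_l$ for the $H_1$-orbits in $B$. They form a basis of $P$ over $KH_1$. Give $b_jh$ the \emph{height} $\psi(h)$, and let $P_i$ be the $K$-span of the elements of $B$ of height $i$.

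Delete from the Novikov inverse of $A$ all terms on which $\psi$ exceeds a large bound. This leaves a matrix $A'$ over $KH_1$ with $AA'=1+C$, where $\psi$ is positive on the supports of the entries of $C$. These supports are finite, so there is $w\geq1$ with
\begin{equation}\label{e:raise}
C(P_i)\subseteq P_{i+1}+\dots+P_{i+w}\qquad\text{for all }i\in\Z .
\end{equation}

For $M>w$, let $Y$ be the set of elements of $B$ whose height is congruent to one of $0,1,\dots,M-w-1$ modulo $M$. This set is invariant under $\psi^{-1}(M\Z)$, and $\sz{Y}=(1-w/M)\sz{P}$. By \eqref{e:raise}, the endomorphism $p_YC$ of $KY$ strictly increases the residue of the height, taken in $\{0,\dots,M-1\}$. Hence it is nilpotent, and $p_YAA'$ restricts to an automorphism of $KY$. Therefore $p_Y(L)=KY$. Since $\sz{P}=\rk L$, it remains to take $M$ large.
\end{proof}

Over $\Z$ we must control all primes simultaneously. This is the purpose of the next two lemmas.

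\begin{lemma}\label{l:primes}
Let $L$ be a submodule of $P=(\Z H)^n$. Then $\rk_{\F_p}L\geq\rk_\Q L$ for all but finitely many primes $p$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:field} to $L\otimes\Q$ with $\varepsilon=1/[G:H]$. The resulting module $\Z Y$ is finitely generated over a subgroup of finite index, so $m\Z Y\subseteq p_Y(L)$ for some integer $m\geq1$. If $p\nmid m$, then $L$ maps onto $\F_pY$, and hence
\[
\rk_{\F_p}L\geq\sz{Y}>\rk_\Q L-1/[G:H].
\]
Both ranks are integer multiples of $1/[G:H]$, so the result follows.
\end{proof}

\begin{lemma}\label{l:rows}
Let $L$ be a submodule of $P=(\Z H)^n$ with $r=[G:H]\rk L\geq1$. Then there is an epimorphism $q:P\to P'=(\Z H)^{r-1}$ with free kernel such that $\rk_Kq(L)=\sz{P'}$ for every test field $K$.
\end{lemma}

\begin{proof}
Let $V_K\subseteq\D_{KH}^n$ be the subspace spanned by the image of $L$. Each row vector in $\Z^n$ defines an element of the dual space $V_K^*$. This space has dimension at least $r$, and it is spanned by the standard row vectors. Call a tuple of vectors in $\Z^n$ \emph{$K$-independent} if it is independent in $V_K^*$. A tuple of length $l$ defines a map $P\to(\Z H)^l$, and it is $K$-independent exactly when the image of $L$ has $\rk_K$ equal to $l/[G:H]$. By Lemma \ref{l:primes}, a $\Q$-independent tuple is $\F_p$-independent for almost all $p$.

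Suppose that $x=(x_1,\dots,x_j)$ is $K$-independent for every $K$, where $0\leq j\leq r-2$. We extend it by one vector. Choose $y\in\Z^n$ such that $(x,y)$ is $\Q$-independent. Let $S$ be the finite set of primes $p$ for which $(x,y)$ is not $\F_p$-independent, and let $s$ be their product. By the Chinese remainder theorem, there is $z\in\Z^n$ such that $(x,z)$ is $\F_p$-independent for every $p\in S$. Since $j+2\leq r$, we can also arrange that $(x,y,z)$ is $\Q$-independent, by adding $s$ times a standard vector to $z$ if necessary. Let $T$ be the finite set of primes $p\notin S$ for which $(x,y,z)$ is not $\F_p$-independent, and let $t$ be their product. Put
\[
x_{j+1}=sy+tz .
\]
Modulo a prime in $S$, this vector is a nonzero multiple of $z$. Modulo a prime in $T$, it is a nonzero multiple of $y$. Over every other test field, $(x,y,z)$ is independent and $s,t$ are nonzero. So $(x,x_{j+1})$ is $K$-independent for every $K$.

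By induction we obtain such a tuple of length $r-1$. Its vectors are linearly independent modulo every prime, so they are rows of a matrix in $\mathrm{GL}_n(\Z)$. The map $q$ that they define has the required properties.
\end{proof}

\begin{theorem}\label{t:summand}
Let $L$ be a submodule of a free $kH$-module $P$, and let $\varepsilon>0$. After passing to a subgroup, there is a decomposition $P=Z\oplus C$ into free modules with $Z\subseteq L$ and $\sz{Z}>\rk L-\varepsilon$.
\end{theorem}

\begin{proof}
It suffices to find, after passing to a subgroup, an epimorphism $f$ from $P$ onto a free module $F$ such that $\ker f$ is free, $f(L)=F$ and $\sz{F}>\rk L-\varepsilon$. Indeed, we can then take $C=\ker f$ and let $Z$ be the image of a section $F\to L$. If $k$ is a field, then Lemma \ref{l:field} provides $f$.

Let $k=\Z$. We may assume that $\rk L>0$ and $1/[G:H]<\varepsilon/2$. Let $q:P\to P'$ be as in Lemma \ref{l:rows} and put $L'=q(L)$, so that $\sz{P'}>\rk L-\varepsilon/2$. Lemma \ref{l:field}, applied over $\Q$, gives a coordinate set $Y_0$ for $P'$ and an integer $m\geq1$ such that
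\[
m\Z Y_0\subseteq p_{Y_0}(L'),\qquad \sz{P'}-\sz{Y_0}<\varepsilon/4 .
\]
Applied over $\F_p$ for each of the finitely many primes $p\mid m$, it gives coordinate sets $Y_p$ such that
\[
p_{Y_p}(L')+p\Z Y_p=\Z Y_p,\qquad \sum_{p\mid m}\bigl(\sz{P'}-\sz{Y_p}\bigr)<\varepsilon/4 .
\]
Let $Y$ be the intersection of $Y_0$ and all the $Y_p$. Then $\sz{Y}>\rk L-\varepsilon$. The abelian group $E=\Z Y/p_Y(L')$ satisfies $mE=0$, and $E=pE$ for every $p\mid m$. Hence $E=0$. The kernel of $f=p_Yq$ is isomorphic to $\ker q\oplus\ker p_Y$, which is free, so $f$ is as required.
\end{proof}

\section{Generating tuples are virtually equivalent}\label{s:generators}

We now compare two epimorphisms onto the same module. The argument is a Steinitz exchange carried out in small blocks. At each step, Theorem \ref{t:summand} supplies one redundant block of generators, which we are free to replace. The group $G$ is as in Subsection \ref{ss:rank} until Theorem \ref{t:main}.

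\begin{proposition}\label{p:steinitz}
Let $P$ be a free $kH$-module and let $\pi,\pi':P\to N$ be epimorphisms. Suppose that $\dim N<\sz{P}$. After passing to a subgroup, there is an automorphism $u$ of $P$ with $\pi u=\pi'$.
\end{proposition}

\begin{proof}
We pass to a subgroup finitely many times without further mention. Put $\delta=\sz{P}-\dim N=\rk(\ker\pi')$. By Theorem \ref{t:summand}, there is a decomposition into free modules
\[
P=C_1\oplus\dots\oplus C_s\oplus Z,\qquad \pi'(Z)=0,\qquad \sz{Z}>3\delta/4,\qquad\sz{C_i}\leq\delta/2 .
\]
For the last condition, make $[G:H]\geq2/\delta$ and split the complement of $Z$ into summands of rank one.

We claim that for $0\leq j\leq s$ there are a decomposition
\begin{equation}\label{e:stage}
P=C'_1\oplus\dots\oplus C'_j\oplus Q_j
\end{equation}
with $Q_j$ free, and isomorphisms $\theta_i:C_i\to C'_i$ with $\pi\theta_i=\pi'|_{C_i}$ for $i\leq j$. For $j=0$ take $Q_0=P$.

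Suppose that \eqref{e:stage} is given and $j<s$. Put
\[
N_j=N/\pi'(C_1+\dots+C_j)=N/\pi(C'_1+\dots+C'_j).
\]
This module is a quotient of $C_{j+1}\oplus\dots\oplus C_s$, so $\dim N_j\leq\sz{Q_j}-\sz{Z}$. The map $\pi$ induces an epimorphism $Q_j\to N_j$, whose kernel $L_j$ therefore satisfies $\rk L_j\geq\sz{Z}>3\delta/4$. By Theorem \ref{t:summand}, we can write $Q_j=Z'\oplus Q_{j+1}$ with both summands free, $Z'\subseteq L_j$ and $\sz{Z'}>\delta/2$. After moving some basis elements from $Z'$ to $Q_{j+1}$, we may assume that there is an isomorphism $\theta:C_{j+1}\to Z'$.

Let $W=C'_1\oplus\dots\oplus C'_j\oplus Q_{j+1}$, so that $P=W\oplus Z'$. Since $Z'\subseteq L_j$, we have $\pi(W)=N$. As $C_{j+1}$ is free, there is $\beta:C_{j+1}\to W$ with $\pi\beta=\pi'|_{C_{j+1}}-\pi\theta$. Then $\theta_{j+1}=\theta+\beta$ is an isomorphism onto a complement $C'_{j+1}$ of $W$, and $\pi\theta_{j+1}=\pi'|_{C_{j+1}}$. This proves the claim.

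For $j=s$, the module $C'=C'_1\oplus\dots\oplus C'_s$ maps onto $N$, and $\sz{Q_s}=\sz{Z}$. Choose an isomorphism $\theta:Z\to Q_s$ and a map $\beta:Z\to C'$ with $\pi\beta=-\pi\theta$. Let $u$ be $\theta_i$ on $C_i$ and $\theta+\beta$ on $Z$. Then $u$ is an automorphism of $P$ and $\pi u=\pi'$.
\end{proof}

The hypothesis on the dimension holds as soon as there is one relation.

\begin{lemma}\label{l:positive}
Let $L$ be a nonzero submodule of a free $kH$-module $P$, and suppose that $P/L$ is torsion-free over $k$. Then $\dim(P/L)<\sz{P}$.
\end{lemma}

\begin{proof}
Choose $0\neq v\in L$. If $k=\Z$, divide $v$ by the greatest common divisor of its coefficients; the result lies in $L$ because $P/L$ is torsion-free. Now $v$ is nonzero in $P\otimes_kK$ for every test field $K$. Since $KH$ embeds in $\D_{KH}$, we get $\rk_KL\geq1/[G:H]$ for every $K$.
\end{proof}

\begin{theorem}\label{t:main}
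Let $G$ be a finitely generated virtually RFRS group, and let $k$ be $\Z$ or a field. Let $N$ be a $kG$-module that is torsion-free over $k$, and let $\pi,\pi':(kG)^n\to N$ be epimorphisms. Then there are a subgroup $H$ of finite index and a $kH$-linear automorphism $u$ of $(kG)^n$ such that $\pi u=\pi'$.
\end{theorem}

\begin{proof}
By restricting to a subgroup of finite index, we may assume that $G$ is RFRS. If $G$ is trivial, then $N$ is a free $k$-module, both maps split, and their kernels are free of the same rank. The result is then clear.

Let $G$ be nontrivial. If $\pi$ and $\pi'$ are both injective, take $u=\pi^{-1}\pi'$. Otherwise $\dim N<n$ by Lemma \ref{l:positive}, and Proposition \ref{p:steinitz} applies.
\end{proof}

\begin{corollary}\label{c:stablyfree}
Let $G$ and $k$ be as in Theorem \ref{t:main}. If $S\oplus(kG)^j\cong(kG)^n$, then $S$ is free of rank $(n-j)[G:H]$ over $kH$ for some subgroup $H$ of finite index.
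\end{corollary}

\begin{proof}
Taking coinvariants shows that $j\leq n$. The module $S$ is the kernel of an epimorphism $(kG)^n\to(kG)^j$. Compare this epimorphism with a coordinate projection, using Theorem \ref{t:main}.
\end{proof}

\section{Finite covers of $2$-complexes}\label{s:complexes}

In this section we apply Theorem \ref{t:main} to the second boundary maps of two complexes. We first arrange, by the usual Tietze moves, that these maps have the same target.

\begin{lemma}\label{l:skeleton}
Let $X$ be a finite $D(2)$-complex and $Y$ a finite $2$-complex, with fundamental groups identified with $G$. Up to homotopy equivalence, we may assume that $X$ and $Y$ have the same $1$-skeleton $\Gamma$, and that the two maps $\pi_1(\Gamma)\to G$ agree.
\end{lemma}

\begin{proof}
Collapse maximal trees, so that each complex has one vertex. For each edge $y$ of $Y$, choose a word $w_y$ in the edges of $X$ that represents the same element of $G$. Attach to $X$ a new edge $y$, and a $2$-cell along $y^{-1}w_y$. This is an elementary expansion. Do the same to $Y$ for each original edge of $X$.
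\end{proof}

\begin{theorem}\label{t:complexes}
Let $G$ be a virtually RFRS group. Let $Y$ be a finite $2$-complex, and let $X$ be a finite $2$-complex or, more generally, a finite $D(2)$-complex. Suppose that $\pi_1(X)$ and $\pi_1(Y)$ are identified with $G$ and that $\chi(X)=\chi(Y)$. Then there are a subgroup $H\leq G$ of finite index and a homotopy equivalence $Y_H\to X_H$ that induces the identity on $H$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be as in Lemma \ref{l:skeleton}. The universal covers $\wt X$ and $\wt Y$ have a common $1$-skeleton $\Gamma'$, so their cellular chain complexes agree in degrees $0$ and $1$. Put $N=\ker\partial_1$. This module is torsion-free over $\Z$. Both $\partial_2^X$ and $\partial_2^Y$ have image $N$, because $\wt X$ and $\wt Y$ are simply connected.

Write $C_2(\wt X)=\im\partial_3\oplus S$, and let $c_i$ denote the number of $i$-cells. The equality of Euler characteristics gives $c_2(X)-c_3(X)=c_2(Y)$. By Corollary \ref{c:stablyfree}, over a subgroup of finite index, $S$ and $C_2(\wt Y)$ are free modules of the same rank. Both map onto $N$. Theorem \ref{t:main}, applied to that subgroup, gives a subgroup $H$ of finite index and a $\Z H$-isomorphism
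\[
u:C_2(\wt Y)\to S,\qquad \partial_2^Xu=\partial_2^Y .
\]

We realize $u$ by a map. Let $e$ be a $2$-cell of $\wt Y$, attached along a loop $\gamma$ in $\Gamma'$. The $2$-skeleton $\wt X^{(2)}$ is simply connected, so $\gamma$ extends to a map of a disc into $\wt X^{(2)}$. If $d\in C_2(\wt X)$ is the class of this disc, then $\partial_2^Xd=\partial_2^Ye$. Hence $u(e)-d$ is a cycle. By the Hurewicz theorem, it is represented by a sphere in $\wt X^{(2)}$. Adding this sphere to the disc, we may assume that $d=u(e)$.

Do this for one cell in each $H$-orbit and extend equivariantly. We obtain an $H$-equivariant cellular map $\wt f:\wt Y\to\wt X$ that is the identity on $\Gamma'$ and induces $u$ in degree $2$. The complex $C_*(\wt X)$ is the direct sum of $S\to C_1\to C_0$ and the acyclic complex $C_3\to\im\partial_3$. The map $\wt f$ sends $C_*(\wt Y)$ isomorphically onto the first summand, so it is a homology isomorphism. The induced map $Y_H\to X_H$ is the identity on fundamental groups, and it is a homotopy equivalence by Whitehead's theorem.
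\end{proof}

Write $d(M)$ for the minimal number of generators of an abelian group $M$. A group $H$ is \emph{efficient} if it is the fundamental group of a finite $2$-complex with Euler characteristic $1-b_1(H)+d(H_2(H;\Z))$.

\begin{corollary}\label{c:D2}
Let $X$ be a finite $D(2)$-complex whose fundamental group $G$ is virtually RFRS. The following are equivalent:
\begin{enumerate}
\item some finite cover of $X$ is homotopy equivalent to a finite $2$-complex;
\item there are a subgroup $H$ of finite index and a finite $2$-complex $Y$ with $\pi_1(Y)\cong H$ and $\chi(Y)\leq\chi(X_H)$.
\end{enumerate}
They hold whenever $G$ has an efficient subgroup of finite index.
\end{corollary}

\begin{proof}
Clearly (1) implies (2). For the converse, wedge $Y$ with $2$-spheres until $\chi(Y)=\chi(X_H)$, and apply Theorem \ref{t:complexes} to $X_H$ and $Y$.

Since $\partial_3$ is split injective, $H_3(X_H;\Z)=0$ and $H_2(X_H;\Z)$ is free abelian. The latter group maps onto $H_2(H;\Z)$. Thus $\chi(X_H)\geq1-b_1(H)+d(H_2(H;\Z))$, and (2) holds if $H$ is efficient.
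\end{proof}

Right-angled Artin groups, fundamental groups of finite aspherical $2$-complexes, and fundamental groups of closed orientable aspherical $3$-manifolds are efficient. So the $D(2)$ problem has a positive answer up to finite covers for every virtually RFRS group that is virtually of one of these types. This includes all closed hyperbolic $3$-manifold groups, by \cite{Ag2}.

\begin{remark}
The passage to a cover in Theorem \ref{t:complexes} cannot be omitted. The trefoil group $T$ is virtually the product of a free group and $\Z$. Hence $G=T*\dots*T$ is virtually a right-angled Artin group, and Theorem \ref{t:complexes} applies to it. If $G$ has $l$ free factors, then \cite{Ni} gives infinitely many homotopy types of finite $2$-complexes with fundamental group $G$ and Euler characteristic $l$ above the minimum. By Theorem \ref{t:complexes}, any finite number of them have finite covers of one common homotopy type.
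\end{remark}

\section{Crossed products of universal odometers}\label{s:odometer}

Let $G$ be an infinite, finitely generated, virtually RFRS group and let $K$ be a field. The profinite completion $\widehat G$ is a Cantor set, on which $G$ acts freely and minimally by left translation, preserving Haar measure. This action is the \emph{universal odometer} of $G$. Let
\[
R=C(\widehat G,K)\rtimes G
\]
be the algebraic crossed product of the algebra of locally constant functions. We describe $R$ in terms of the module $P=KG$, and then apply the results above.

\begin{lemma}\label{l:union}
The algebra $R$ is isomorphic to the directed union of the algebras $\End_{KH}(P)$, where $H$ runs over the subgroups of finite index in $G$.
\end{lemma}

\begin{proof}
It is enough to consider normal subgroups $H$. The algebra $R$ is the union of the subalgebras $K^{G/H}\rtimes G$. Let $G$ act on $P$ by left multiplication, and let a function $f$ on $G/H$ act by $x\mapsto f(xH)x$ for $x\in G$. This gives homomorphisms $K^{G/H}\rtimes G\to\End_{KH}(P)$, compatible with the inclusions.

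Fix a transversal for $H$. As $t$ runs over the transversal and $x$ runs over $G$, the elements $1_{xH}\,xt^{-1}$ form a $K$-basis of $K^{G/H}\rtimes G$. Such an element sends $t$ to $x$ and kills the rest of the transversal. These maps form a $K$-basis of $\End_{KH}(P)$.
\end{proof}

Since $P$ is free over every $KH$, two elements $b,c\in R$ satisfy $c\in bR$ if and only if $cP\subseteq bP$.

\begin{theorem}\label{t:odometer}
Let $G$ be an infinite, finitely generated, virtually RFRS group and let $K$ be a field. Then $C(\widehat G,K)\rtimes G$ is an exchange ring of stable rank one.
\end{theorem}

\begin{proof}
Suppose that $aR+bR=R$. Choose $H$ such that $a$ and $b$ are $KH$-linear, and let $\pi:P\to P/bP$ be the quotient map. Then $\pi a$ is also an epimorphism. Theorem \ref{t:main}, applied to $H$, gives a unit $u\in R$ with $\pi u=\pi a$. Thus $(u-a)P\subseteq bP$, and so $u=a+by$ for some $y\in R$. Hence $R$ has stable rank one.

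Now let $a\in R$ be arbitrary. If $a(1-a)=0$, then $e=a$ is the required idempotent. Suppose that $a(1-a)\neq0$. Choose an RFRS subgroup of finite index over which $a$ is linear, and measure sizes and dimensions relative to it. Put $I=aP$ and $J=(1-a)P$. Since $I+J=P$, the natural map
\[
\pi:P\to P/I\oplus P/J
\]
is onto. Its kernel contains $a(1-a)P\neq0$, so Lemma \ref{l:positive} gives
\[
\dim(P/I)+\dim(P/J)<\sz{P}.
\]

Apply Theorem \ref{t:summand} to $I$ and to $J$, with $\varepsilon$ small. After passing to a subgroup, we obtain free modules $C_0$ and $C_1$, mapping onto $P/I$ and $P/J$ respectively, with $\sz{C_0}+\sz{C_1}\leq\sz{P}$. Enlarging $C_0$, we may assume that $C_0\oplus C_1\cong P$. The direct sum of the two maps is then a second epimorphism from $P$ onto $P/I\oplus P/J$.

By Proposition \ref{p:steinitz}, after passing to a further subgroup, there is a decomposition $P=P_0\oplus P_1$ with $\pi(P_0)\subseteq P/I\oplus0$ and $\pi(P_1)\subseteq0\oplus P/J$. This says that $P_0\subseteq J$ and $P_1\subseteq I$. The projection $e\in R$ onto $P_1$ along $P_0$ therefore satisfies $e\in aR$ and $1-e\in(1-a)R$.
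\end{proof}

\begin{corollary}
Let $F$ be a nontrivial finitely generated free group. Among the minimal actions of $F$ on the Cantor set $X$ that preserve a Borel probability measure, there is a comeager set of actions for which $C(X,K)\rtimes F$ is an exchange ring of stable rank one for every field $K$.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.5]{DMT}, the conjugacy class of the universal odometer is comeager in this space of actions. Free groups are RFRS, so Theorem \ref{t:odometer} applies.
\end{proof}

\begin{remark}
Neither property is inherited from the building blocks of $R$. If $H$ is a nontrivial finitely generated RFRS group, then $KH$ maps onto $K[t,t^{-1}]$, which is not an exchange ring and does not have stable rank one. Both properties pass to corners and quotients, so no $M_n(KH)$ has either of them. This differs from the situation in \cite[Theorem 4.1]{Be}, where stable rank one is inherited from the reduced $C^*$-algebras of the subgroups of finite index.
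\end{remark}

\end{document}
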